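\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\n}{\mathbf{n}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Classical Solitons of the Faddeev Model With Nonzero Hopf Charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Faddeev model for maps from $\R^{1+3}$ to $\Sp^2$. We prove that it has a real analytic static solution of finite energy in all but finitely many Hopf classes, and that some such solutions have knotted field lines. In each of the remaining classes we obtain a continuous weak solution which is analytic off a line. The solutions minimize the energy among axially symmetric fields. Their regularity comes from a one-form whose exterior derivative is, up to lower order terms, a sum of squares.
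\end{abstract}

\section{Introduction}

Write $(t,x)=(x^\mu)$ for the points of $\R^{1+3}$, with the metric ${\rm diag}(1,-1,-1,-1)$. A field of the Faddeev model \cite{F} is a map $\n:\R^{1+3}\to\Sp^2$, and its Lagrangian is
\[
\mathcal L(\n)=\frac12\partial_\mu\n\cdot\partial^\mu\n-\frac14(\partial_\mu\n\wedge\partial_\nu\n)\cdot(\partial^\mu\n\wedge\partial^\nu\n).
\]
The field equations form the quasi-linear system
\begin{equation}\label{eq}
\n\wedge\partial_\mu\partial^\mu\n+\big[\partial_\mu\big(\n\cdot[\partial^\mu\n\wedge\partial^\nu\n]\big)\big]\partial_\nu\n=0 .
\end{equation}
Static weak solutions are the critical points of
\begin{equation}\label{E}
E(\n)=\frac12\int_{\R^3}\Big(\sum_i|\partial_i\n|^2+\sum_{i<j}|\partial_i\n\wedge\partial_j\n|^2\Big)dx .
\end{equation}
A continuous field which tends to $p=(0,0,1)$ at infinity has a Hopf invariant $Q\in\pi_3(\Sp^2)=\mathbb Z$, called its charge.

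The model was designed to have solitons, that is, smooth localized solutions with $Q\ne0$ whose field lines $\n^{-1}(y)$ are linked or knotted. These were found numerically by Faddeev--Niemi \cite{FN} and Battye--Sutcliffe \cite{BS}. Lin and Yang \cite{LY} proved that $E$ has a minimizer in a Sobolev class for infinitely many charges, and that the least energy is of order $|Q|^{3/4}$, the lower bound being that of Vakulenko--Kapitanski \cite{VK}. Whether these minimizers are smooth is open, see \cite{AK,GHY}. For the Cauchy problem, Lei, Lin and Zhou \cite{LLZ} constructed global small solutions in two space dimensions, and proposed the evolution of particle-like solutions as the next subject. The large global solutions found since then are perturbations of geodesic solutions \cite{LZZ}, short pulses \cite{LWW}, or equivariant planar maps \cite{GG}. As far as we know, no smooth static solution on $\R^3$ with finite energy and $Q\neq0$ has been proved to exist. The purpose of this paper is to construct such solutions.

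\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] For every integer $Q\ne0$, system \eqref{eq} has a static weak solution of finite energy which is continuous on $\R^3$, tends to $p$ at infinity, has charge $Q$, and is real analytic off the $x_3$-axis.
\item[(ii)] There is a constant $Q_0$ such that for $|Q|\ge Q_0$ this solution is real analytic on all of $\R^3$.
\item[(iii)] Let $w_0\ge2$. For every sufficiently large prime $m$ there is a static solution $\n$ of finite energy, real analytic on $\R^3$ and tending to $p$ at infinity, with the following property. For all $y$ in a nonempty open subset of $\Sp^2$, one component of $\n^{-1}(y)$ is a $(w,m)$ torus knot with $w_0\le w<m$.
\end{enumerate}
\end{thm}

By Lorentz invariance, \eqref{eq} therefore has global classical solutions of every charge $|Q|\ge Q_0$ which travel at any speed less than one. The theorem has limits. We do not compute $Q_0$, and for $|Q|<Q_0$ we do not prove smoothness on the axis. Our solutions minimize $E$ only within a symmetry class. Their energy is comparable to $|Q|$, so for large charge they are not the minimizers of \cite{LY}.

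Axially symmetric fields, and minimization among them, go back to Kundu--Rybakov \cite{KR} and Kapitanski--Ladyzhenskaya \cite{KL}; see also \cite{Ry}. The real difficulty is regularity. The reduced energy is a polyconvex, nonconvex integral in two variables with nonstandard growth, and its coefficients are singular on the axis. For the model integrand $|Du|^2+(\det Du)^2$, Fusco and Hutchinson \cite{FH} proved continuity and partial regularity. Bauman, Owen and Phillips \cite{BOP} obtained \textit{a priori} estimates for smooth solutions of related problems in elasticity, and the function $z$ of section 4 is adapted from their work. Polyconvexity alone cannot give more than partial regularity, since Guerra and Tione \cite{GT} have found a singular minimizer of a smooth strongly polyconvex integral in two dimensions.

The planar statement which we need is the following. Let $\Omega\subset\R^2$ be open and let $\Sigma$ be a closed oriented surface. Let $\gamma_x$, $x\in\Omega$, be a smooth family of metrics on $\Sigma$, and let $\omega>0$ and $V$ be smooth on $\Omega\times\Sigma$. For $u:\Omega\to\Sigma$ let $S=|du|^2$ and let $J$ be the Jacobian, both measured with $\gamma_x$. Put
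\begin{equation}\label{F}
\mathcal F(u)=\int\Big(\frac12\,\omega(x,u)(S+J^2)+V(x,u)\Big)dx .
\end{equation}
By \emph{coefficient bounds} we mean $C^3$ bounds for $\gamma^{\pm1}$ and $\omega^{\pm1}$ and a bound for $|\partial_yV|$, in a fixed finite atlas of $\Sigma$.

\begin{thm}\label{planar}
\begin{enumerate}
\item[(a)] Let $u\in W^{1,2}_{loc}(\Omega;\Sigma)$ and $J\in L^2_{loc}$. Suppose that on all sufficiently small discs about each point, $u$ minimizes $\mathcal F$ among maps with the same trace. Then $u$ is smooth.
\item[(b)] There is $\epsilon_0>0$, depending only on the coefficient bounds, with the following property. If $u$ is a smooth critical point of $\mathcal F$ on $B_r$ and $\int_{B_r}(1+S+J^2)\le\epsilon_0$, then on $B_{r/2}$ the differential $du$ has a bound and a modulus of continuity which depend only on $r$ and the coefficient bounds.
\end{enumerate}
\end{thm}

To see the idea, take a flat target, constant coefficients and $J>0$, and let $\vartheta$ be the rotation angle in the polar decomposition of $Du$. On solutions, the exterior derivative of
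\[
\sigma=\frac12\big(\partial_2u\cdot d\partial_1u-\partial_1u\cdot d\partial_2u\big)+\frac12J^2\,d\vartheta
\]
is a weighted sum of squares of second derivatives, see \eqref{squares}. This takes the place of convexity. It also survives a deformation of the integrand to the Dirichlet integrand, which lets us pass from smooth solutions to Sobolev minimizers.

In section 2 we recall some standard results and construct the symmetric minimizers. In section 3 we deduce Theorem \ref{main} from Theorem \ref{planar}; this includes the analysis on the axis and the knotting. Theorem \ref{planar} is proved in section 4.

\section{Preliminaries and Estimates for Axially Symmetric Fields}

We shall use three classical results.

\begin{thm}\label{classical}
\begin{enumerate}
\item[(A)] {\rm(\cite{AF})} If $L(x,y,P)$ is continuous, quasiconvex in $P$, and $0\le L\le C(1+|P|^2)$, then $\int L(x,u,Du)$ is weakly lower semicontinuous in $W^{1,2}$ on bounded domains.
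\item[(B)] {\rm(\cite{Mo})} A $C^1$ critical point of a smooth integrand which satisfies the strict Legendre--Hadamard condition is smooth. It is analytic if the integrand is analytic.
\item[(C)] {\rm(\cite{Ev})} Let $|D^2L|\le\Lambda$ and let $L(P)-|P|^2/4$ be quasiconvex. Suppose that $\int_{B_1}L(Dv)$ exceeds the minimum for the same trace by at most $\epsilon$. Then for affine $\ell$ and $\theta\le1/2$,
\[
\int_{B_\theta}|Dv-D\ell|^2\le C(\Lambda)\Big(\theta^{-2}\int_{B_{2\theta}}|v-\ell|^2+\epsilon\Big).
\]
\end{enumerate}
\end{thm}

In \cite{Ev} one has $\epsilon=0$. The additive error passes unchanged through the hole-filling proof.

Let $(\rho,\theta,\zeta)$ be cylindrical coordinates, $H=\{(\rho,\zeta):\rho>0\}$, and let $m\ge1$ be an integer. We consider the fields
\begin{equation}\label{ansatz}
\n_1+i\n_2=e^{im\theta}(N_1+iN_2),\qquad \n_3=N_3,\qquad N:H\to\Sp^2 .
\end{equation}
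Let $f\in[0,\pi]$ be the angle between $N$ and $p$, let $\phi$ be the longitude of $N$, and put
\[
R=\sin f,\qquad\psi=1-\cos f,\qquad J=N\cdot(N_\rho\wedge N_\zeta)=\psi_\rho\phi_\zeta-\psi_\zeta\phi_\rho .
\]
Then $E(\n)=\pi I(N)$, where
\begin{equation}\label{I}
I(N)=\int_He(N)\,d\rho\,d\zeta,\qquad e(N)=\rho\big(|\nabla N|^2+J^2\big)+\frac{m^2}{\rho}\big(R^2+|\nabla\psi|^2\big).
\end{equation}
Let $X$ be the set of $N\in W^{1,2}_{loc}(H;\Sp^2)$ with $I(N)<\infty$ and $\int_H\psi/\rho<\infty$.

\begin{lem}\label{basic}
For $N\in X$ and $0<r\le\infty$,
\begin{equation}\label{hardy}
\int_{\rho<r}\frac{\psi^2}{\rho^3}\le\int_{\rho<r}\frac{|\nabla\psi|^2}{\rho},\qquad\int_H\rho\psi^3\le CI^3,\qquad\int_H\frac\psi\rho\le C(I+I^3).
\end{equation}
There is an integer $\deg N$ such that $\int_H\chi(\psi)J=2\pi\deg N\int_0^2\chi$ for every continuous $\chi$ vanishing near $0$. Moreover
\begin{equation}\label{lower}
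I(N)\ge4m\int_HR|J|+\int_H\rho|\nabla f|^2,\qquad\int_HR|J|\ge\pi^2|\deg N| .
\end{equation}
\end{lem}

\begin{proof}
For almost every $\zeta$ the function $\psi(\cdot,\zeta)$ has a limit at $\rho=0$, and the limit is zero. The first inequality is then Hardy's. The second is Sobolev's inequality for $\n-p$ in $\R^3$, since $|\n-p|^2=2\psi$ and the axis has zero capacity. The third follows from these and from $\psi\le2R^2$ on $\{\psi\le3/2\}$.

By the Cauchy--Schwarz inequality, $|N-p||N_\zeta|$ and $\psi|\psi_\zeta|/\rho^2$ are integrable on $H$. Hence $\sup_\zeta\psi(\rho,\zeta)\to0$ along some sequences $\rho\to\infty$ and $\rho\to0$. Between two such lines $N-p\in W^{1,2}$. So $H$ is exhausted by rectangles on whose boundaries $N\to p$ uniformly. The degree formula for planar $W^{1,2}$ maps, which follows from the density of smooth maps \cite{SU}, gives the integer $\deg N$.

Finally $|\nabla N|^2=|\nabla f|^2+R^2|\nabla\phi|^2$, and
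\[
\rho R^2|\nabla\phi|^2+\frac{m^2}\rho|\nabla\psi|^2\ge2mR|J|,\qquad\rho J^2+\frac{m^2}\rho R^2\ge2mR|J| .
\]
Letting $\chi(\psi)$ increase to $R$ completes \eqref{lower}.
\end{proof}

Fix a smooth $\chi_0$ supported in $[1/2,3/2]$ with $2\pi\int\chi_0=1$, so that
\begin{equation}\label{deg}
\deg N=\int_H\chi_0(\psi)J .
\end{equation}
The reflection $\zeta\to-\zeta$ preserves $I$ and reverses the degree.

\begin{lem}\label{test}
(a) For every $m$ there is $N\in X$ of degree $1$ with $I(N)<12\pi^2m$.

(b) For every $\epsilon>0$ there is $d\ge1$ such that, for all large $m$, some $N\in X$ of degree $d$ has $I(N)\le(4\pi^2+\epsilon)md$.
\end{lem}

\begin{proof}
(a) For $m=1$ take $\tan(f/2)e^{i\phi}=2\rho/(2\zeta\pm i(\rho^2+\zeta^2-1))$. This is the Hopf map in stereographic coordinates. Its two nonzero singular values equal $4/(1+|x|^2)$, so $E=32\pi^2$ and $I=32\pi<12\pi^2$.

For $m\ge2$ let $(s,\vartheta)$ be polar coordinates about $(m,0)$, and take $\phi=\pm\vartheta$, $f=\pi(1-s/\sqrt2)_+$. From $\sin x\le4x(\pi-x)/\pi^2$ we get
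\[
\int\frac{R^2}{s^2}=\pi^2\int_0^\pi\frac{\sin^2x}{x(\pi-x)}dx\le8 .
\]
On the circle of radius $s\le\sqrt2$ the mean of $\rho$ is $m$, and the mean of $1/\rho$ is $(m^2-s^2)^{-1/2}\le\sqrt2/m$. Hence
\[
I\le m(\pi^3+8+4\pi^2)+\sqrt2\,m(\pi+\pi^3/2)<105m<12\pi^2m .
\]

(b) Put $a=\sqrt d$ and use polar coordinates about $(m/a,0)$. Take $\phi=\pm d\cdot\vartheta$, and let $f$ decrease linearly from $\pi$ at $s=a$ to $0$ at $s=a+\pi$ and be constant elsewhere. On this annulus $e(N)\le(1+o(1))(m/a)(1+4a^2R^2)$ as $m\to\infty$. Thus
$I\le(1+o(1))\,4\pi^2md\,(1+\pi/a)(1+1/(2d))$.
\end{proof}

The next lemma is an instance of concentration-compactness \cite{Li}, which was applied to \eqref{E} in \cite{LY}.

\begin{lem}\label{cc}
Let $N_k\in X$ have degree $d\ne0$, and let $I(N_k)\to I_\infty<\infty$. Then there are finitely many $N^j\in X$ of nonzero degree with $\sum_j\deg N^j=d$ and $\sum_jI(N^j)\le I_\infty$.
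\end{lem}

\begin{proof}
Put $D_k=\chi_0(\psi_k)J_k$. We have $|D_k|\le C|\nabla N_k|^2$ and $|D_k|\le C\psi_k|J_k|$. By \eqref{hardy}, the regions $\rho>1/\epsilon$ and $\rho<\epsilon$ therefore contribute at most $C\epsilon$ to $\int|D_k|$.

Let $e_{k,i}$ be the integral of $e(N_k)+\psi_k/\rho$ over the strip $i<\zeta<i+1$, so that $\sum_ie_{k,i}\le C$. On the rectangle $(\epsilon,1/\epsilon)\times(i,i+1)$, Sobolev's inequality gives
\[
\int|D_k|\le C\|\psi_k\|_{L^4}^2\|J_k\|_{L^2}\le C_\epsilon e_{k,i}^{3/2}.
\]
List the strips as $i_k(1),i_k(2),\dots$ in order of decreasing $e_{k,i}$. Outside the first $l$ rectangles the integral of $|D_k|$ is at most $C\epsilon+C_\epsilon l^{-1/2}$, uniformly in $k$.

Pass to a subsequence along which each difference $i_k(l)-i_k(l')$ is eventually constant or diverges. This groups the indices $l$ into classes. For each class, translate $N_k$ accordingly in $\zeta$ and take a weak limit $N^j$ in $W^{1,2}_{loc}(H)$. The minors of $\nabla N_k$ converge in distributions and are bounded in $L^2_{loc}$, so $J_k$ and $D_k$ converge weakly in $L^2_{loc}$. Lower semicontinuity and \eqref{hardy} give $N^j\in X$ and $\sum_jI(N^j)\le I_\infty$. The uniform bound on the tails gives $\sum_j\deg N^j=d$. By \eqref{lower} only finitely many degrees are nonzero, and we discard the other limits.
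\end{proof}

Call $N\in X$ a \emph{minimizer} if it minimizes $I$ among the maps in $X$ of the same degree.

\begin{prop}\label{exist}
(a) For every $m$ there is a minimizer of degree $1$ with $I(N)<12\pi^2m$.

(b) For every $\epsilon>0$ there is $K$ such that, for all large $m$, there is a minimizer of some degree $d\ge1$ with $I(N)\le Km$ and $I(N)\le(4\pi^2+\epsilon)md$.
\end{prop}

\begin{proof}
(a) Apply Lemma \ref{cc} to a minimizing sequence. By \eqref{lower} and Lemma \ref{test}, $\sum|\deg N^j|\le2$. The degrees add up to $1$, so there is just one $N^j$, and it has degree $1$.

(b) Let $Km$ be the bound in Lemma \ref{test}(b). Minimize $I/|\deg|$ over the maps of nonzero degree with $I\le Km$. The degrees are bounded, so Lemma \ref{cc} applies to a subsequence of a minimizing sequence. One of the $N^j$ attains the infimum. It is a minimizer, since a map of the same degree and smaller energy would have a smaller ratio.
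\end{proof}

\section{Proof of Theorem \ref{main}}

Parts (i) and (ii) follow from Proposition \ref{exist}(a) with $m=|Q|$ and the next proposition, after a reflection if necessary.

\begin{prop}\label{reg}
Let $N$ be a minimizer with $I(N)\le Km$, and define $\n$ by \eqref{ansatz}. Then $\n$ is a static weak solution. It is continuous on $\R^3$, tends to $p$ at infinity, has charge $\pm m\deg N$, and is analytic off the axis. If $m\ge m_0(K)$, it is analytic on $\R^3$.
\end{prop}

We prove this in three steps and then turn to part (iii).

\bigskip\noindent\textbf{The equation, and regularity off the axis}\bigskip

For $\varphi\in C_0^\infty(\R^3;\R^3)$ let $\n_\epsilon=(\n+\epsilon\varphi)/|\n+\epsilon\varphi|$. On the support of $\varphi$ the $2\times2$ minors of $\nabla\n_\epsilon$ are bounded by those of $\nabla\n$ and by $1+|\nabla\n|$, up to a constant. Thus $E(\n_\epsilon)$ is differentiable at $\epsilon=0$. The derivative is linear in $\varphi$ and invariant under the circle action in \eqref{ansatz}, so it is unchanged when $\varphi$ is averaged over this action. For averaged $\varphi$, the field $\n_\epsilon$ comes from some $N_\epsilon\in X$, whose degree \eqref{deg} is continuous in $\epsilon$ and hence constant. So the derivative vanishes, and $\n$ is a weak solution.

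The functional $I/2$ has the form \eqref{F} with $\Sigma=\Sp^2$ and
\begin{equation}\label{coef}
W=1+\frac{m^2R^2}{\rho^2},\quad\gamma=\frac1W\Big(g_{\Sp^2}+\frac{m^2}{\rho^2}dN_3^2\Big),\quad\omega=\rho W,\quad V=\frac{m^2R^2}{2\rho}.
\end{equation}
Indeed the Jacobian measured with $\gamma$ is $J/\sqrt W$. Suppose that a competitor lowers the energy on a small disc $D\Subset H$. Then both maps have small Dirichlet integral on $D$, so they have the same degree by \eqref{deg}. This contradicts minimality. Theorems \ref{planar}(a) and \ref{classical}(B) now show that $N$ is analytic in $H$.

\bigskip\noindent\textbf{Estimates for $\sup\psi$}\bigskip

\begin{lem}\label{sup}
There are absolute constants $c,C>0$ with the following property. Let $D\Subset H$ be a disc of radius $\varrho$, and put $a=\int_D(|\nabla\psi|^2+\varrho^{-2}\psi^2)$. If $a\le c$ and $\varrho a\|J\|_{L^2(D)}\le c$, then $\psi\le C\sqrt a$ at the center of $D$.
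\end{lem}

\begin{proof}
We may assume $a>0$. On some concentric circle $\psi\le C\sqrt a=:1-\cos f_0$, where $f_0<\pi/4$ if $c$ is small. Inside this circle, replace $f$ by $\min(f,(2f_0-f)_+)$ and keep $\phi$. This is composition with a Lipschitz map of $\Sp^2$, and the new $\psi$ is less than $1/2$ there. By \eqref{deg} and Sobolev's inequality the degree changes by at most
\[
C\int_D\psi^2|J|\le C\varrho a\|J\|_{L^2(D)}<1,
\]
so it does not change. No term of $e(N)$ increases, and $R^2$ decreases strictly where $f_0<f<2f_0$. Since $N$ is continuous and minimizing, $f\le f_0$ inside the circle.
\end{proof}

Put $\mathcal E(r)=\int_{\rho<r}e(N)$. For the disc of radius $r/2$ about $(r,\zeta)$, \eqref{hardy} gives $a\le Cr\mathcal E(2r)/m^2$. Also $\|J\|^2_{L^2(D)}\le2Km/r$. Hence
\begin{equation}\label{supr}
\sup_\zeta\psi(r,\zeta)\le\frac Cm\big(r\,\mathcal E(2r)\big)^{1/2}
\end{equation}
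whenever $Kr/m$ and $K^3r^3/m$ are small. This holds for every $m$ if $r$ is small, and for all $r\le1$ if $m\ge m_0(K)$.

Thus $N\to p$ uniformly as $\rho\to0$. In a region $\rho\ge r_1$ we apply Lemma \ref{sup} to discs of radius $r_1/2$. By \eqref{hardy}, $a\to0$ as the center goes to infinity. So $\n$ is continuous and tends to $p$ at infinity.

It follows that $N$ defines a class in $\pi_2(\Sp^2)$, and \eqref{ansatz} induces a homomorphism from $\pi_2(\Sp^2)$ to $\pi_3(\Sp^2)$. For a radial map of degree one supported in a small disc of $H$, the preimage of $-p$ is a circle, and the preimage of a point on the equator winds $m$ times around it. Hence $\n$ has charge $\pm m\deg N$.

\bigskip\noindent\textbf{Estimates near the axis for $m\ge m_0(K)$}\bigskip

Let $r\le1$, and let $\eta(\rho)\geq0$ be a cutoff equal to $1$ for $\rho\le r/2$ and to $0$ for $\rho\ge r$. Vary $N$ by $\tan(f_\epsilon/2)=e^{\epsilon\eta}\tan(f/2)$, keeping $\phi$. The density $e(N_\epsilon)$ and its $\epsilon$-derivative are bounded by a multiple of $e(N)$, and $N_\epsilon\in X$ has the degree of $N$. The first variation gives
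\begin{multline*}
\int\eta N_3\Big[\rho\big(|\nabla N|^2+2J^2\big)+\frac{m^2}\rho\big(R^2+2|\nabla\psi|^2\big)\Big]\\
=-\int\eta'\Big[\rho\psi_\rho+\rho JR^2\phi_\zeta+\frac{m^2}\rho R^2\psi_\rho\Big].
\end{multline*}
The bracket on the right is at most $(\rho/m+R)\,e(N)$ in absolute value. By \eqref{supr}, $N_3\ge1/2$ for $\rho\le1$. Using $R^2\le2\psi$ and \eqref{supr} again, we obtain
\begin{equation}\label{iter}
\mathcal E(r/2)\le C\Big[\frac1m+\Big(\frac{\mathcal E(2r)}{m^2r^3}\Big)^{1/4}\Big]\mathcal E(r),\qquad r\le1,
\end{equation}
with an absolute constant $C$.

The inequality $\mathcal E(r)\le Kmr^7$ holds for $r=2$ and $r=1$. If it holds for $2r$ and $r$, the factor in \eqref{iter} is at most $C(K)m^{-1/4}\le2^{-7}$, so it holds for $r/2$. From here on the constants may depend on $m$ and $K$. We have shown that
\begin{equation}\label{decay}
\mathcal E(r)\le Cr^7\quad(r\le1),\qquad R\le C\rho^2\quad(\rho\le1).
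\end{equation}

For small $r$ and any $\zeta$, consider
\[
u(x)=r^{-1}(N_1,N_2)\big((r,\zeta)+rx\big),\qquad|x|\le1/2 .
\]
By \eqref{decay}, $|u|\le Cr$ and $\int(|Du|^2+(\det Du)^2)\le Cr^4$. The map $u$ is a smooth critical point of a functional \eqref{F}. Its coefficients are $\gamma$, $\omega/r$ and $V/r$ from \eqref{coef}, evaluated at $\rho=r(1+x_1)$ and $(N_1,N_2)=ry$. They are smooth on $|y|\le1$, uniformly in $r$ and $\zeta$, and we extend them to a torus. Theorem \ref{planar}(b), applied on a fixed small disc, shows that the gradients $Du$ are equicontinuous near $0$. They tend to zero in $L^2$, so $Du(0)\to0$ as $r\to0$, uniformly in $\zeta$.

Together with $R/\rho\to0$, this shows that $\nabla\n\to0$ at the axis. Hence $\n\in C^1(\R^3)$. In a chart of $\Sp^2$ the integrand of \eqref{E} is analytic and satisfies the strict Legendre--Hadamard condition. Theorem \ref{classical}(B) completes the proof of Proposition \ref{reg}.

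\bigskip\noindent\textbf{Knotted field lines}\bigskip

We prove (iii). Let $\epsilon$ be small depending on $w_0$, and take $K$, $N$ and $d$ from Proposition \ref{exist}(b), with $m$ a large prime. Then $\n$ is analytic on $\R^3$, and $d\le K$. The constants below are absolute.

For a regular value $\tau\in(0,\pi)$ of $f$, the set $\{f=\tau\}$ consists of finitely many disjoint smooth loops $\Gamma\subset H$. Orient them as the boundary of $\{f<\tau\}$, and let $w(\Gamma)$ be the winding number of $\phi$ along $\Gamma$. If $G\Subset H$ is a component of $\{f\ne\tau\}$, then Stokes' theorem gives
\begin{equation}\label{cap}
\int_GJ=2\pi(1\pm\cos\tau)\sum_{\Gamma\subset\partial G}w(\Gamma).
\end{equation}
In the same way $\sum_\Gamma w(\Gamma)=d$.

By \eqref{lower}, $\int R|J|\le(\pi^2+\epsilon)d$ and $\int\rho|\nabla f|^2\le\epsilon md$. Also $\int(R^2+|\nabla\psi|^2)/\rho\le Cd/m$. Hence
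\[
\int R|\nabla f|\le C\sqrt\epsilon\,d,\qquad\int\frac{R|\nabla\psi|}\rho\le\frac{Cd}m .
\]
By the coarea formula, $\int R|J|\ge2\pi\int_0^\pi\sin^2\tau\sum_\Gamma|w(\Gamma)|\,d\tau$. Applying the coarea formula to the other two integrals as well, we find a regular value $\tau\in(\pi/4,3\pi/4)$ for which
\begin{equation}\label{level}
\sum_{w(\Gamma)<0}|w(\Gamma)|\le C\epsilon d,\qquad\sum_\Gamma|\Gamma|\le C\sqrt\epsilon\,d,\qquad\sum_\Gamma\int_\Gamma\frac{dl}\rho\le\frac{Cd}m .
\end{equation}
Here $|\Gamma|$ is the length. For large $m$, the last bound shows that $\rho$ varies by at most a factor $2$ on each loop and inside it.

Suppose that $w(\Gamma)<w_0$ for all $\Gamma$. Call a loop short if $|\Gamma|\le\epsilon^{1/4}$. At most $C\epsilon^{1/4}d$ loops are not short. So, for small $\epsilon$, the positive winding numbers of the short loops add up to at least $3d/4$. Let $U$ be the union of the interiors of the short loops, and sum \eqref{cap} over the components $G\subset U$. Every short loop bounds at least one of them, and no loop bounds more than two. Therefore
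\[
\int_U|J|\ge\frac{3d}4-C\epsilon d\ge\frac d2 .
\]
On the other hand, the isoperimetric inequality gives
\[
\int_U\frac1\rho\le C\sum_{\Gamma\ \rm short}|\Gamma|\int_\Gamma\frac{dl}\rho\le\frac{C\epsilon^{1/4}d}m .
\]
Since $\int\rho J^2\le Cmd$, we get $\int_U|J|\le C\epsilon^{1/8}d$. This is a contradiction for small $\epsilon$.

Hence some loop has winding number $w\ge w_0$, and $w\le2d<m$ by \eqref{level}. Rotating this loop about the axis gives an unknotted torus. Let $y\in\Sp^2$ have polar angle $\tau$. On the torus, $\n=y$ means that $\phi+m\theta$ has a given value modulo $2\pi$. As $w$ and $m$ are coprime, this set is a single $(w,m)$ torus knot. The same holds for all polar angles near $\tau$, because $\tau$ is a regular value. This proves Theorem \ref{main}, given Theorem \ref{planar}.

\section{Gradient Estimates}

In this section we prove Theorem \ref{planar}. For a $2\times2$ matrix $P=(P^\alpha_i)$, with target index $\alpha$, write $S=|P|^2$ and $J=\det P$. For a map $u$, $P$ is the matrix of $du$ in an oriented $\gamma$-orthonormal frame.

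We first truncate the integrand. For $M\ge1$ let $h(J)$ be smooth and even, with $h(0)=0$ and $0\le h''\le1$, such that $h''=1$ on $[-M,M]$ and $h''=0$ outside $[-2M,2M]$. Put $g=Jh'-h$. Then $g'=Jh''$, $|h'|\le2M$, and
\begin{equation}\label{hg}
0\le h\le\min(J^2/2,MS),\quad0\le g\le\min(J^2/2,4h),\quad h'^2+J^2h''\le16g .
\end{equation}
Let $\alpha(S)$ and $\beta(S)$ be fixed smooth monotone functions of $\delta\log(1+S)$. We take $\alpha=1$ when this argument is at most $1$, and $\alpha=4M$ when it is at least $2$. We take $\beta=1$ when it is at most $2$, and $\beta=0$ when it is at least $3$. Define
\begin{equation}\label{L}
L(P)=\frac12\int_0^S\alpha+\beta(S)h(J),\qquad L_s=(1-s)\,2MS+sL\quad(0\le s\le1).
\end{equation}
Each $L_s$ has the same form as $L$, with $(1-s)4M+s\alpha$ and $s\beta$ in place of $\alpha$ and $\beta$. When we discuss $L_s$ we denote these again by $\alpha,\beta$.

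Throughout, $\delta$ is small depending on $M$. We write $\delta_M$ for any constant of the form $C(M)\delta$. Put
\[
A=2\,\partial L_s/\partial S=\alpha+2\beta'h,\qquad z=\tfrac12A(1+S)+\beta g .
\]
Then $|A-\alpha|\le\delta_M$, so that $A\ge1/2$, and
\begin{equation}\label{slow}
|\alpha'|+|\beta'|+(1+S)|\beta''|+|\partial_SA|+|\partial_JA|\le\frac{\delta_M}{1+S}.
\end{equation}
For $s=1$, \eqref{hg} and \eqref{slow} give $z\le C(1+L)$ with an absolute constant.

\begin{lem}\label{qc}
We have $S/2\le L_s\le3MS$. The function $L_s-2MS$ is constant outside a compact set, and $L_s-S/4$ is quasiconvex.
\end{lem}

\begin{proof}
Only the last claim needs proof, and we may take $s=1$. Since $h$ is the supremum of its tangent lines $\ell$,
\[
L-\frac S4=\sup_\ell\Big\{\ell(J)+\Big[\frac12\int_0^S\alpha-\frac S4-(1-\beta)\ell(J)\Big]\Big\}.
\]
The bracket is convex in $P$. Indeed, its Hessian is at least $1/2$ where $\beta=1$, and at least $4M-1/2-2M-\delta_M$ elsewhere. As $\ell(J)$ is a null Lagrangian, the claim follows.
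\end{proof}

\medskip\noindent\textbf{The pointwise inequality}\bigskip

Define
\[
\Theta(P)=\Big(\frac A2P+\beta g\,\frac{P+{\rm sgn}(J)\cof P}{S+2|J|}\Big)\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
This function is $C^1$, since $g=J^2/2$ near $J=0$. It satisfies $\Theta(OPO')=O\Theta(P)O'$ for $O\in O(2)$ and $O'\in SO(2)$. Let $P_1,P_2$ be the columns of $P$. On $\{J\ge0,\ P\ne0\}$,
\begin{equation}\label{form}
\Theta:dP=\frac A2(P_2\cdot dP_1-P_1\cdot dP_2)+\beta g\,d\vartheta,
\end{equation}
where $\vartheta=\arg\big(P^1_1+P^2_2+i(P^2_1-P^1_2)\big)$.

In the next lemma $P$, $\nabla_1P$ and $\nabla_2P$ are arbitrary matrices, and $\nabla$ acts on functions of $P$ by the chain rule. Put
\begin{gather*}
\sigma=\Theta:\nabla P,\qquad\mathcal D=\nabla_1\Theta:\nabla_2P-\nabla_2\Theta:\nabla_1P,\\
\mathbf r=A(\nabla_1P_1+\nabla_2P_2)+P\,\nabla A+\cof P\,\nabla(\beta h'),\qquad\mathbf q=\nabla_2P_1-\nabla_1P_2,\\
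\mathcal R^2=|\mathbf r|^2+(A+\beta h''|J|)\,|\mathbf q|^2 .
\end{gather*}
If $P=Du$ with a flat target, then $\mathbf q=0$ and $\mathbf r=\dv DL_s(Du)$.

\begin{lem}\label{key}
There are absolute constants $C_0,C$ such that $G^2:=\mathcal D+C_0\mathcal R^2$ is nonnegative and
\begin{equation}\label{G}
\begin{gathered}
|\nabla\sqrt z|\le CG,\qquad|\nabla P|\le C\sqrt{1+\beta S}\,G,\\
|\nabla\Theta|\le C\sqrt z\,G,\qquad|\sigma|\le Cz^{3/4}G .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
By invariance we may take $P={\rm diag}(\lambda_1,\lambda_2)$ with $\lambda_1,\lambda_2\ge0$. The eight entries of $\nabla P$ split into two groups, which are exchanged when the indices $1$ and $2$ are exchanged. Accordingly $\mathcal D=\mathcal D_1+\mathcal D_2$. We assume no order between $\lambda_1$ and $\lambda_2$, so it suffices to treat the group
\[
a=\nabla_1P^1_1,\quad b=\nabla_1P^2_2,\quad c=\nabla_2P^1_2,\quad b+q=\nabla_2P^2_1 .
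\]
Here $q$ is a component of $\mathbf q$. Put
\[
j=\nabla_1J=\lambda_2a+\lambda_1b,\quad\kappa=\frac{\beta h''}A,\quad k=\kappa\lambda_2j,\quad t=\frac{\lambda_1}{\lambda_1+\lambda_2},\qu\xi=a+c+k ,
\]
with $t=1/2$ if $P=0$. Put also
\[
T=b^2+tc^2+(1-t)(a^2+\kappa j^2),\qquad Y^2=T+A^{-2}|\mathbf r|^2+(1+\kappa J)q^2 .
\]
Since $k((1-t)a+tb)=(1-t)\kappa j^2$, we have the identity
\begin{equation}\label{squares}
b^2-ac+tk(b-c)=T-\xi\big(tc+(1-t)a\big).
\end{equation}
Moreover $t^2\lambda_2^2=t(1-t)J$, so that
\begin{equation}\label{tk}
(tk)^2\le\kappa J\,T .
\end{equation}

By \eqref{slow}, the first component of $\mathbf r$ differs from $A\xi$ by at most $\delta_M(|a|+|b|)$. From $a=(1-t)a+t(\xi-c-k)$, \eqref{tk} and $\kappa J\le4M$ we get $|a|\le C(M)\sqrt T+|\xi|$. For small $\delta$ it follows that
\begin{equation}\label{xi}
|a|+|b|\le C(M)Y,\qquad|\xi|\le\delta_MY+|\mathbf r|/A .
\end{equation}
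We also have, with absolute constants,
\begin{equation}\label{ac}
|a|+|c|\le C\sqrt{1+\kappa S}\;Y,\qquad\sqrt J\,(|a|+|c|)\le C\sqrt S\;Y .
\end{equation}
For the first bound, if $t\ge1/2$ then $c^2\le2T$ and $k^2\le4\kappa JT$, while if $t\le1/2$ then $a^2\le2T$ and $k^2\le2\kappa ST$. In either case the remaining entry is bounded through $a+c=\xi-k$. The second bound follows from $J\le2St(1-t)$.

By \eqref{slow} and \eqref{xi},
\begin{equation}\label{dA}
|\nabla_1A|+|\nabla_1(\beta g)-A\lambda_1k|\le\delta_M\,Y/\sqrt{1+S},
\end{equation}
and the left side vanishes for $S\le1$. Taking the exterior derivative of \eqref{form}, we find
\[
\mathcal D_1=A\big(b(b+q)-ac\big)+\frac{\nabla_1A}2\big(\lambda_2(b+q)-\lambda_1c\big)+\nabla_1(\beta g)\,\frac{b+q-c}{\lambda_1+\lambda_2},
\]
where the last term is absent if $P=0$. Note that $\lambda_1\le t\sqrt{2S}$. Hence \eqref{squares}--\eqref{dA} and Young's inequality give
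\[
\mathcal D_1\ge A\Big[T-\xi\big(tc+(1-t)a\big)+q(b+tk)\Big]-\delta_MY^2\ge\frac12AY^2-C\mathcal R^2 .
\]
Adding the same inequality for $\mathcal D_2$, we can choose $C_0$ so that $G^2\ge AY^2/2$ for each of the two groups.

The bound for $\nabla P$ now follows from \eqref{ac} and $\kappa\le2\beta$. By \eqref{dA}, $\nabla_1z$ equals $A(\lambda_2b-\lambda_1c+\lambda_1\xi)$ up to an error $\delta_M\sqrt{1+S}\,Y$. Thus
\[
|\nabla_1z|\le CA\sqrt{1+S}\,Y\le C\sqrt z\,G .
\]
Next,
\[
|\nabla\Theta|\le C\Big(A|\nabla P|+\sqrt S\,|\nabla A|+\frac{|\nabla(\beta g)|}{\sqrt S}+\frac{\beta g}S|\nabla P|\Big).
\]
The first three terms are at most $C\sqrt z\,G$ by \eqref{tk}, \eqref{ac} and \eqref{dA}. The last vanishes if $J=0$. Otherwise, by \eqref{ac} and $g\le J^2/2$, it is at most $C\beta g\,G/\sqrt{SJ}\le C\sqrt{\beta g}\,G$. Finally, the first term of \eqref{form} contributes at most $CA\sqrt S\,Y\le C\sqrt z\,G$ to $\sigma$, and the second at most $C\beta g\,G/\sqrt J\le Cz^{3/4}G$.
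\end{proof}

\medskip\noindent\textbf{Estimates for smooth solutions}\bigskip

\begin{prop}\label{apriori}
There is $\epsilon_0>0$, depending only on the coefficient bounds, with the following property. Let $u$ be a smooth critical point of $\int(\omega L(P)+V)$ on $B_r$ with $\int_{B_r}z\le\epsilon_0$. Then on $B_{r/2}$ the differential $du$ has a bound and a modulus of continuity which depend only on $r$ and the coefficient bounds. They do not depend on $M$ or $\delta$.
\end{prop}

\begin{proof}
Fix a metric connection on the bundle $T\Sigma$ over $\Omega\times\Sigma$, for instance the one induced by $dx^2+\gamma_x$. Let $\nabla$ be its pullback by $x\mapsto(x,u(x))$. By the equivariance of $\Theta$, the one-form $\sigma$ does not depend on the frame.

In a chart we have $P=\mathsf E(x,u)Du$ with $\mathsf E$ smooth. Hence $|\mathbf q|\le C(|P|+|J|)$. With $\nu=\det\mathsf E$, the Euler--Lagrange system reads
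\begin{multline*}
\partial_i\big(\omega A\gamma_{ab}u^b_i+\omega\nu\beta h'(\cof Du)^a_i\big)\\
=\omega_aL+\frac12\omega A\,\partial_a\gamma_{bc}\,u^b_iu^c_i+\omega\nu_a\beta h'\det Du+V_a ,
\end{multline*}
where the subscript $a$ on $\omega,\nu,V$ denotes $\partial/\partial y^a$. Expand the left side using $\dv\cof Du=0$. The terms containing $\nu_a$ cancel, and we are left with
\[
\omega(\mathsf E^T\mathbf r)_a=\omega_a(L-\beta h'J)+O\big(A(1+S)+\beta|h'||P|\big).
\]
Since $L-\beta h'J=\frac12\int_0^S\alpha-\beta g$, \eqref{hg} gives $|\mathbf r|\le Cz$, and then $\mathcal R\le Cz$. The two-form $d\sigma$ differs from $\mathcal D\,dx_1\wedge dx_2$ by a curvature term of size at most $C(1+S)|\Theta||P|\le Cz^2$. Thus
\begin{equation}\label{dsigma}
d\sigma\ge(G^2-Cz^2)\,dx_1\wedge dx_2 .
\end{equation}

Test \eqref{dsigma} with $\eta^4$, where $\eta\in C_0^\infty(B_r)$ and $0\le\eta\le1$. By \eqref{G} and Young's inequality,
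\[
\int\eta^4G^2\le C\int\big(\eta^2|\nabla\eta|^2z^{3/2}+\eta^4z^2\big)\le C\int\eta^4z^2+C\int|\nabla\eta|^4z .
\]
The embedding $W^{1,1}\subset L^2$ and $|\nabla z|\le C\sqrt z\,G$ give
\[
\int\eta^4z^2\le C\Big(\int|\nabla(\eta^2z)|\Big)^2\le C\epsilon_0\int\eta^4G^2+C\Big(\int|\nabla\eta|z\Big)^2 .
\]
For small $\epsilon_0$ we obtain interior bounds for $G$ in $L^2$ and for $\sqrt z$ in $W^{1,2}$. Hence $z$ is bounded in $L^q_{loc}$ for every finite $q$, and $u$ is uniformly H\"older continuous.

So there is a uniform $\varrho_0$ such that, for $x_0\in B_{r/2}$, one frame covers the graph of $u$ over $B_{2\varrho_0}(x_0)$. Repeat the preceding argument on this disc with the flat connection of the frame. Now $\sigma=\Theta:dP$. For $\varrho=\varrho_0e^{-\tau}$ put
\[
\Psi(\tau)=\varrho+\int_{B_\varrho(x_0)}G^2,
\]
and let $\bar z(\tau)\ge1/4$ be the mean of $z$ on $\partial B_\varrho(x_0)$. Both are bounded at $\tau=0$. We may subtract a constant from $\Theta$ without changing $\oint\sigma$. Therefore
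\[
\oint\sigma\le\oint|\nabla\Theta|\oint|\nabla P|\le C\Big(\oint\sqrt z\,G\Big)^2\le C\bar z\,\varrho\oint G^2 .
\]
Also $\int_{B_\varrho}z^2\le C\varrho$. By \eqref{dsigma} and \eqref{G} we conclude that
\begin{equation}\label{ode}
\Psi\le-C\bar z\,\Psi',\qquad\big|(\sqrt{\bar z}\,)'\big|^2\le-C\Psi' .
\end{equation}

The second inequality gives $\bar z\le C(1+\tau)$. The first then gives $\Psi\le C(1+\tau)^{-c}$ for some $c\in(0,1)$. Integrating the second over dyadic intervals of $\tau$ improves the bound on $\bar z$ to $C(1+\tau)^{1-c}$. The first now yields $\Psi\le C\exp(-\tau^c/C)$. Consequently the mean oscillation of $P$ on $B_\varrho(x_0)$ is at most
\[
\frac C\varrho\int_{B_\varrho}\sqrt z\,G\le C(1+\tau)^{1/2}\exp(-\tau^c/C).
\]
This is integrable in $\tau$. Summing over dyadic discs gives the bound and the modulus of continuity.
\end{proof}

Theorem \ref{planar}(b) follows at once. On any bounded set of matrices we have $L=(S+J^2)/2$ and $z=(1+S+J^2)/2$, once $M$ is large and $\delta$ is small.

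\bigskip\noindent\textbf{Regularity for the truncated integrands}\bigskip

In this part $M$ and $\delta$ are fixed, and constants may depend on them. We begin with maps into $\R^2$ and the integrals $\int L_s(Du)$.

Let $u\in C^1\cap W^{2,2}_{loc}$ and $\mathbf r=\dv DL_s(Du)$. The function $\beta S$ is bounded, and $\Theta$ is globally Lipschitz. For any constant matrix $P_0$, the form $\mathcal D\,dx_1\wedge dx_2$ is the distributional exterior derivative of $(\Theta(Du)-\Theta(P_0)):d(Du)$. So Lemma \ref{key} gives, for all test functions $\eta$,
\begin{equation}\label{cacc}
\int\eta^2|D^2u|^2\le C_1\int\big(|\nabla\eta|^2|Du-P_0|^2+\eta^2|\mathbf r|^2\big),
\end{equation}
with $C_1$ independent of $s$.

Let $\mathcal S$ be the set of $s\in[0,1]$ with the following property: every map which minimizes $\int L_s(Du)$ on all discs compactly contained in its domain belongs to $W^{2,2}_{loc}$ and satisfies \eqref{cacc} with $\mathbf r=0$. Harmonic functions are smooth, so $0\in\mathcal S$.

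For discs centered at $x_0$, let $\Phi(r)$ be the mean over $B_r$ of $|Du-(Du)_{B_r}|^2$. We say that $u$ is \emph{almost minimizing at} $x_0$ for $L_s$ if, for some $\mu,K,r_0>0$ and all $r\le r_0$,
\begin{equation}\label{almost}
\int_{B_r}L_s(Du)\le\min_{v\in u+W_0^{1,2}(B_r)}\int_{B_r}L_s(Dv)+Kr^\mu\int_{B_r}(1+|Du|^2).
\end{equation}

\begin{lem}\label{excess}
Let $s_0\in\mathcal S$. For all $s$ in a neighborhood of $s_0$, \eqref{almost} implies $\Phi(r)\le Cr^{\mu'}$ for $r\le r_0$. Here $\mu'>0$ and $C$ depend on $u$ only through $\mu,K,r_0$ and $\int_{B_{r_0}}|Du|^2$.
\end{lem}

\begin{proof}
Let $v$ be a local minimizer for $L_{s_0}$ in $B_1$. By \eqref{cacc}, Poincar\'e's inequality on annuli and hole filling,
$\int_{B_\theta}|D^2v|^2\le C\theta^{\mu_0}\int_{B_1}|Dv-(Dv)_{B_1}|^2$ for $\theta\le1/2$ and some $\mu_0\in(0,1)$. Hence, for $\theta\le1/4$,
\begin{equation}\label{aff}
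\inf_{\ell\ \rm affine}\int_{B_{2\theta}}|v-\ell|^2\le C\theta^{4+\mu_0}\int_{B_1}|Dv-(Dv)_{B_1}|^2 .
\end{equation}
The same holds for solutions of constant coefficient Legendre--Hadamard systems.

We claim that there are $\theta,\epsilon>0$ with the following property. If $|s-s_0|<\epsilon$ and $\int_{B_1}L_s(Du)$ exceeds the minimum by at most $\epsilon\Phi(1)$, then $\Phi(\theta)\le\Phi(1)/2$.

Fix $\theta$ and suppose that no $\epsilon$ works. We get counterexamples $u_k$ with $s_k\to s_0$. Put $P_k=(Du_k)_{B_1}$ and $\epsilon_k^2=\Phi_k(1)>0$. After passing to a subsequence,
\[
v_k=\epsilon_k^{-1}\big(u_k-(u_k)_{B_1}-P_kx\big)
\]
converges to some $v$, weakly in $W^{1,2}$ and strongly in $L^2$. The map $v_k$ is within $o(1)$ of minimizing the integral of
\[
L^k(P)=\epsilon_k^{-2}\big(L_{s_k}(P_k+\epsilon_kP)-L_{s_k}(P_k)-\epsilon_kDL_{s_k}(P_k):P\big).
\]
Suppose that $\epsilon_k\to0$, or $\epsilon_k\to\infty$, or $|P_k|\to\infty$. By Lemma \ref{qc}, a subsequence of $DL^k$ converges locally uniformly to a linear map, and $|DL^k(P)|\le C|P|$. So $v$ solves a constant coefficient Legendre--Hadamard system with uniform ellipticity constants. In the remaining case we may assume $\epsilon_k\to\bar\epsilon\in(0,\infty)$ and $P_k\to\bar P$. Then $\bar\epsilon v+\bar Px$ is a local minimizer for $L_{s_0}$. This follows from Theorem \ref{classical}(A), on joining a competitor to $u_k$ across an annulus of small energy. In both cases $v$ satisfies \eqref{aff}. Theorem \ref{classical}(C) gives $\limsup\Phi_k(\theta)/\epsilon_k^2\le C\theta^{\mu_0}$, with $C$ independent of $\theta$. This is a contradiction if $\theta$ is small, and the claim is proved.

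Let $a_i$ be the largest of the means of $1+|Du|^2$ over $B_{r_0},B_{\theta r_0},\dots,B_{\theta^ir_0}$. By the claim and \eqref{almost},
\[
\Phi(\theta^{i+1}r_0)\le\tfrac12\Phi(\theta^ir_0)+C\theta^{i\mu}a_i .
\]
Thus $\Phi(\theta^ir_0)\le C\lambda^ia_i$ for some $\lambda<1$. This gives $\sqrt{a_{i+1}}\le(1+C\lambda^{i/2})\sqrt{a_i}$. Hence $a_i$ is bounded, and the lemma follows.
\end{proof}

\begin{lem}\label{all}
$\mathcal S=[0,1]$.
\end{lem}

\begin{proof}
For $s$ near a point of $\mathcal S$, local minimizers are $C^1$ by Lemma \ref{excess} and Campanato's criterion. They are then smooth and satisfy \eqref{cacc}. So $\mathcal S$ is open.

Let $s_k\in\mathcal S$ tend to $s$, and let $u$ minimize $\int_BL_s(Du)$ on a disc $B$. Let $u_k$ minimize
\[
\int_B\Big(L_{s_k}(Dv)+\sqrt{1+|v-u|^2}\Big),\qquad v\in u+W^{1,2}_0(B).
\]
Since $L_{s_k}\to L_s$ uniformly, comparison with $u$ shows that $u_k\to u$ in measure and weakly in $W^{1,2}$. By Poincar\'e's inequality, $u_k$ is almost minimizing at each point, with $\mu=1$. So $u_k\in C^1$. It solves $\dv DL_{s_k}(Du_k)=\mathbf r_k$, where $|\mathbf r_k|\le1$ and $\mathbf r_k\to0$ in $L^2$. Difference quotients and G{\aa}rding's inequality give $u_k\in W^{2,2}_{loc}$. Thus $u_k$ satisfies \eqref{cacc}, and this inequality passes to the limit. So $\mathcal S$ is closed.
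\end{proof}

\begin{prop}\label{trunc}
Let $B\Subset\Omega$ be a disc and let $u\in W^{1,2}(B;\Sigma)$. Then $\int_B(\omega L(P)+V)$ has a minimizer among $W^{1,2}$ maps into $\Sigma$ with the trace of $u$, and every minimizer is smooth in $B$.
\end{prop}

\begin{proof}
Embed $\Sigma$ in a Euclidean space and extend the integrand by tangential projection. Existence then follows from Lemma \ref{qc} and Theorem \ref{classical}(A).

Let $w$ be a minimizer. For almost every $r$,
\[
\int_{B_r}|Dw|^2\le Cr\int_{\partial B_r}|Dw|^2+Cr^2 .
\]
If the right side is small, this follows by comparison with the projection to $\Sigma$ of the harmonic extension of $w|_{\partial B_r}$. Otherwise it follows from the bound on the total energy. By Morrey's lemma, $w\in C^{0,\mu}_{loc}$ for some $\mu\in(0,1)$.

Fix $x_0$. After an affine change of a chart we may assume $w(x_0)=0$ and $\gamma(x_0,0)={\rm Id}$. For small $r$ we have $|w|\le Cr^\mu$ on $B_r=B_r(x_0)$. Let $v:B_r\to\R^2$ minimize $\int L(Dv)$ with the trace of $w$. Let $\Pi_\tau$ be the radial $1$-Lipschitz map which is the identity for $|y|\le\tau$ and vanishes for $|y|\ge2\tau$. For $\tau\ge Cr^\mu$, comparison of $v$ with $\Pi_\tau v$ gives
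\[
\int_{|v|>\tau}|Dv|^2\le C\int_{\tau<|v|<2\tau}|Dv|^2 .
\]
Filling the hole and iterating up to $\tau=r^{\mu/2}$, we get $\int_{|v|>\tau}|Dv|^2\le Cr^c\int_{B_r}|Dw|^2$ for some $c>0$. For this $\tau$, the map $\Pi_\tau v$ takes values in the chart, so it is a competitor for $w$. On the range of both maps the integrand differs from $\omega(x_0,0)L+V(x_0,0)$ by at most $Cr^{\mu/2}(1+|P|^2)$.

Hence $w$ is almost minimizing at $x_0$ for $L$, with locally uniform constants. Lemmas \ref{excess} and \ref{all} give $w\in C^1$, and Theorem \ref{classical}(B) gives smoothness.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{planar}(a)}\bigskip

Let $B$ be a small disc on which $u$ minimizes $\mathcal F$. Take $M=k$ in \eqref{L}. As $\delta\to0$ we have $L\to S/2+h(J)\le(S+J^2)/2$, while $L\le3MS$. So we can choose $\delta$ such that the resulting integrand $L^{(k)}$ satisfies
\[
\int_B\big(\omega L^{(k)}(du)+V\big)\le\mathcal F(u)+1/k .
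\]
Let $\tilde u_k$ be smooth, uniformly bounded maps into the ambient Euclidean space, with $\tilde u_k\to u$ in $L^2(B)$. Apply Proposition \ref{trunc} with $V+|y-\tilde u_k(x)|^2$ in place of $V$. We obtain smooth minimizers $u_k$, with the trace of $u$, such that
\begin{equation}\label{final}
\int_B\Big(\omega(x,u_k)L^{(k)}(du_k)+V(x,u_k)+|u_k-\tilde u_k|^2\Big)\le\mathcal F(u)+o(1).
\end{equation}

The coefficient bounds do not depend on $k$ or $B$. Since $z\le C(1+L^{(k)})$, inequality \eqref{final} gives $\int_Bz\le\epsilon_0$ for $u_k$, if $B$ is small and $k$ is large. By Proposition \ref{apriori}, a subsequence of $u_k$ converges to a map $w$ in $C^1_{loc}(B)$ and weakly in $W^{1,2}(B)$. Fatou's lemma in \eqref{final} yields
\[
\mathcal F(w)+\int_B|w-u|^2\le\mathcal F(u).
\]
The map $w$ has the trace of $u$, so $\mathcal F(u)\le\mathcal F(w)$. Hence $u=w\in C^1(B)$, and $u$ is smooth by Theorem \ref{classical}(B). This proves Theorem \ref{planar}, and with it Theorem \ref{main}.

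\end{document}
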